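\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{table}{section}
\numberwithin{equation}{section}

\title{Fourfolds with good reduction everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no Calabi--Yau fourfold over $\Q$ has good reduction at every
prime. The main step is a sharpening of Fontaine's ramification bound for
crystalline representations of orthogonal type. For arbitrary varieties with
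good reduction everywhere, we show that the off-diagonal Hodge numbers vanish
in degree four if Dedekind zeta functions have no zeros to the right of $7/8$,
and in degree five under the generalized Riemann hypothesis.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview}
\label{overview}

Smooth proper varieties over $\Q$ with good reduction at every prime are
scarce. The evident examples, such as flag varieties and toric varieties, have
only algebraic cohomology. Say that $H^m(X)$ is \emph{diagonal} if the Hodge
numbers $h^{i,j}(X)$ with $i+j=m$ and $i\neq j$ all vanish. The standard
conjectures on $L$-functions imply that good reduction everywhere forces
$H^m(X)$ to be diagonal for $m\leq 10$; see \cite{Me,ChL}. The motive of
Ramanujan's cusp form appears in weight $11$. Two problems arise from this
prediction:
\begin{itemize}
\item[\textbf{1}:] Prove that $H^m(X)$ is diagonal for $m$ as large as
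possible, assuming nothing about the $L$-functions of $X$.
\item[\textbf{2}:] Show that familiar families with non-diagonal cohomology,
such as Calabi--Yau varieties and hypersurfaces, have no member with good
reduction everywhere.
\end{itemize}

The case $m=1$ of \textbf{1} is the theorem of Fontaine \cite{Fo1} and
Abrashkin that there is no abelian variety over $\Z$. The same authors went on
to $m\leq 3$ \cite{Ab1,Fo2}, thereby excluding K3 surfaces and Calabi--Yau
threefolds. Their method goes back to Tate \cite{Ta}. It plays an upper bound
for wild ramification against analytic lower bounds for discriminants. To our
knowledge, $m=4$ has been reached only under the generalized Riemann hypothesis,
by Abrashkin (see \cite{Ab2,Ab3}), and $m=5$ not at all.

For $1/2\leq\theta\leq1$, let $Z(\theta)$ be the statement that no Dedekind zeta
function has a zero with real part greater than $\theta$. Thus $Z(1)$ is
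trivially true and $Z(1/2)$ is the generalized Riemann hypothesis. Our main
result, Theorem~\ref{main}, says the following about any $X$ with good reduction
everywhere.
\begin{itemize}
\item[(a)] If $h^{4,0}(X)\leq 1$, then $H^4(X)$ is diagonal.
\item[(b)] If $Z(7/8)$ holds, then $H^4(X)$ is diagonal.
\item[(c)] If $Z(1/2)$ holds, then $H^5(X)=0$.
\end{itemize}
Part (a) is unconditional and settles \textbf{2} for Calabi--Yau fourfolds. On
\textbf{1} we fall well short of the predicted range, and (b) and (c) are
conditional as stated. The hypothesis of (b) is the subject of very recent work.
The half-plane $\re s>7/8$ is shown to be free of zeros of Dirichlet
$L$-functions in \cite{OAI}, and the preprints \cite{CT,Liu} give zero-free
half-planes for all number fields. We have checked neither these preprints nor
the abscissa they reach, so we keep $Z(7/8)$ as an explicit hypothesis. Part (b)
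is unconditional as soon as a half-plane of that width is accepted.

Section~\ref{galois} collects what we need about Galois representations.
Section~\ref{orth} proves the new ramification bound. Section~\ref{analytic}
derives discriminant bounds under each hypothesis, and Section~\ref{fields} uses
them to classify certain fields ramified only at $7$. Section~\ref{hodge}
returns to varieties. Table~\ref{compare} shows how the upper and lower bounds
compare in the three cases.

\section{Galois representations}
\label{galois}

This section contains only background. We write $G_K$ for the absolute Galois
group of a field $K$ and put $G_p=G_{\Q_p}$. The prime $p$ is odd, and the
cyclotomic character $\chi$ has Hodge--Tate weight $1$.

\subsection{Slopes and root discriminants}
Let $G_p^v$ be the ramification groups in the upper numbering of \cite{Se1}. The
\emph{slope} of a finite Galois module or a finite Galois extension is the least
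$s\geq0$ such that $G_p^v$ acts trivially for all $v>s$. We use the same word
over other local fields.

Let $L/\Q$ be Galois and unramified outside $p$; here and below, this phrase
refers to finite primes only. Let $s$ be its slope, $e$ its ramification index,
$I^v$ the image of $G_p^v$, and $q$ the order of a Sylow $p$-subgroup of
$\Gal(L/\Q)$. Hilbert's formula for the different shows that the root
discriminant $\delta$ of $L$ satisfies
\begin{equation}
\label{upper}
\frac{\log\delta}{\log p}=\int_{-1}^\infty\Bigl(1-\frac1{|I^v|}\Bigr)dv
\leq\Bigl(1-\frac1e\Bigr)+s\Bigl(1-\frac1q\Bigr).
\end{equation}

\subsection{Fontaine--Laffaille representations}
\label{FL}
Consider finite $\Z_p$-modules $N$ with a filtration
$N=\Fil^0\supseteq\dots\supseteq\Fil^{p-1}=0$ and linear maps
$\varphi_i:\Fil^i\to N$, such that $\varphi_i=p\varphi_{i+1}$ on $\Fil^{i+1}$
and the images of the $\varphi_i$ span $N$. Fontaine and Laffaille \cite{FL}
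define an exact, fully faithful, contravariant functor from these objects to
finite $\Z_p[G_p]$-modules. We call the modules in its essential image
\emph{FL representations}. They are closed under subquotients. They include
$T/p^nT$ for every stable lattice $T$ in a crystalline representation with
Hodge--Tate weights in $[0,p-2]$.

When $N$ is killed by $p$, the jumps $w_1\leq\dots\leq w_d$ of its filtration
are the \emph{weights} of the representation. The multiset of weights is
additive in exact sequences, and for $T/pT$ it is the multiset of Hodge--Tate
weights. The representation $\F_p(i)$ comes from the line $N_i=\F_pe_i$ with
jump $i$ and $\varphi_i(e_i)=e_i$. An FL representation all of whose composition
factors are $\F_p(i)$ is the twist by $\chi^i$ of an unramified one.

The general ramification bound is due to Fontaine \cite{Fo2} and Abrashkin
\cite{Ab1}.

\begin{lemma}
\label{fontaine}
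An FL representation killed by $p$ with weights in $[0,w]$ has slope at most
$w/(p-1)$.
\end{lemma}

\subsection{Passage to characteristic $p$}
\label{norms}
Let $K_\infty$ be generated over $\Q_p$ by a compatible system of $p$-power
roots of $-p$, and put $G_\infty=G_{K_\infty}$. Let $k=\overline{\F}_p$ and
$F=k((u))$. The field of norms identifies the inertia subgroup of $G_\infty$
with $G_F$ \cite{Wi}.

Write $Y^{(p)}$ for the matrix obtained from $Y$ by raising each entry to the
$p$th power. Let $M$ be an FL representation killed by $p$, with weights
$w_1\leq\dots\leq w_d$. By Breuil's comparison (\cite{Br}; see also
\cite[\S2]{HLM}), the restriction of $M$ to $G_F$ is the space of row vectors
$x\in(F^{\rm sep})^d$ satisfying
\begin{equation}
\label{phimod}
x^{(p)}=xC,\qquad C=Au^\mu,\qquad
u^\mu=\operatorname{diag}(u^{w_1},\dots,u^{w_d}),
\end{equation}
for some \emph{constant} matrix $A\in\GL_d(k)$.

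This restriction detects the slope. Indeed the first break of $K_\infty/\Q_p$ is
$p/(p-1)>1$. Hence $G_p^1G_\infty=G_p$, and $G_p^v\cap G_\infty=G_F^v$ for
$0<v\leq1$ \cite[\S3.3]{Wi}. So $G_p^v=G_p^1G_F^v$ in this range. Since $G_p^1$
acts trivially on $M$ by Lemma~\ref{fontaine}, we have the following.

\begin{lemma}
\label{transfer}
If the restriction of $M$ to $G_F$ has slope at most $s<1$, then so does $M$.
\end{lemma}

\section{A slope bound for orthogonal type}
\label{orth}

In this section we prove Theorem~\ref{slope}, which replaces $w$ by $w-1$ in
Lemma~\ref{fontaine} for a class of orthogonal representations. The reason for
the gain is that the matrix entry joining an isotropic line to its dual line is
absent from the orthogonal Lie algebra. Measuring weights in the adjoint
representation is familiar from deformation theory, as in \cite{BL}. Bounding
ramification by perturbing equations is the principle of \cite{Fo1} and, over
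$K_\infty$, of \cite{CL}.

Fix $2\leq w\leq p-2$. Throughout the section $M$ is an FL representation killed
by $p$ such that
\begin{itemize}
\item[(O1)] the weights of $M$ lie in $[0,w]$, and each of $0$ and $w$ occurs at
most once;
\item[(O2)] there is a perfect symmetric equivariant pairing
$M\times M\to\F_p(w)$.
\end{itemize}

\subsection{The invariant form}
Let $E/F$ be the finite Galois extension cut out by $M$, and write $E=k((t))$.
An $\F_p$-basis of the solutions of \eqref{phimod} forms the rows of a matrix
$X\in\GL_d(E)$ with $X^{(p)}=XC$. Define $\rho:\Gal(E/F)\to\GL_d(\F_p)$ by
$\tau(X)=\rho(\tau)X$. The Gram matrix $Q$ of the basis satisfies
$\rho Q\rho^{T}=\chi^wQ$, and therefore $\rho^TQ^{-1}\rho=\chi^wQ^{-1}$.

Choose $z\in F^{\rm sep}$ with $z^{p-1}=u^w$. By the case $d=1$ of
\eqref{phimod}, $G_F$ acts on $z$ through $\chi^w$. So
\[
B=z^{-1}X^TQ^{-1}X
\]
is a symmetric matrix in $\GL_d(F)$, and
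\begin{equation}
\label{Bfrob}
B^{(p)}=u^{-w}C^TBC.
\end{equation}

We will work over the ring $R=k[y][[t]]$, with $y$ an indeterminate. Let $\nu$
be the $t$-adic valuation on $R[1/t]$, normalized by $\nu(u)=1$. The valuation
of a matrix is the least valuation of an entry.

\begin{lemma}
\label{form}
One has $B\in\GL_d(k[[u]])$, and $\nu(B_{ij})\geq1$ whenever $w_i+w_j>w$.
\end{lemma}

\begin{proof}
Equation \eqref{Bfrob} and its inverse read
\[
(B_{ij})^p=u^{w_i+w_j-w}(A^TBA)_{ij},\qquad
((B^{-1})_{ij})^p=u^{w-w_i-w_j}((A^TBA)^{-1})_{ij}.
\]
As $A$ is constant, the first gives $p\nu(B)\geq\nu(B)-w$. So the integer
$\nu(B)$ is at least $-w/(p-1)>-1$. The second gives $\nu(B^{-1})\geq0$ in the
same way. The first then also gives the last assertion.
\end{proof}

\subsection{A contraction}
For a matrix $g$ over $R$ put $\Psi(g)=Cg^{(p)}C^{-1}$. Up to conjugation by
$A$, the $(i,j)$ entry of $\Psi(g)-1$ is $u^{w_i-w_j}((g-1)_{ij})^p$. Thus
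always
\begin{equation}
\label{crude}
\nu(\Psi(g)-1)\geq p\,\nu(g-1)-w.
\end{equation}
Similitudes of $B$ satisfy a better estimate.

\begin{lemma}
\label{contract}
Let $g\in\GL_d(R)$ satisfy $g^TBg=\lambda B$ with $\lambda\in R$, and suppose
$\nu(g-1)\geq c\geq1/p$. Then $\nu(\Psi(g)-1)\geq pc-(w-1)$.
\end{lemma}

\begin{proof}
Only an entry with $w_j-w_i=w$ needs attention. By (O1) there is at most one,
namely $(i,j)=(1,d)$ with $w_1=0$ and $w_d=w$. Let $\xi$ be the last column of
$g-1$. The $(d,d)$ entry of $g^TBg=\lambda B$ says
\[
2B_{1d}\xi_1=(\lambda-1)B_{dd}-2\sum_{i>1}B_{id}\xi_i-\xi^TB\xi.
\]
By Lemma~\ref{form}, $\nu(B_{id})\geq1$ for $i>1$, and so $B_{1d}$ is a unit.
Also $\nu(\lambda-1)\geq c$, because $(\lambda-1)B=g^TBg-B$. Hence
\[
\nu(\xi_1)\geq\min(c+1,2c)\geq c+1/p,
\]
which gives $\nu(u^{-w}\xi_1^p)\geq pc+1-w$.
\end{proof}

\subsection{Deforming an automorphism}
We now join a deep element of $\Gal(E/F)$ to the identity by a line of
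substitutions. The contraction lets us carry the solutions of \eqref{phimod}
along this line.

\begin{thm}
\label{slope}
A representation $M$ satisfying {\rm(O1)} and {\rm(O2)} has slope at most
$(w-1)/(p-1)$.
\end{thm}

\begin{proof}
By Lemma~\ref{transfer} it is enough to bound the slope $b$ of $E/F$. Suppose
that $b>(w-1)/(p-1)$. Let $\Gamma_i$ be the lower ramification groups of
$\Gamma=\Gal(E/F)$. Let $\Gamma_m$ be the last nontrivial one, so that $m\geq1$,
and choose $\tau\neq1$ in $\Gamma_m$. Define a continuous $k$-algebra
homomorphism
\[
\sigma:E\to R[1/t],\qquad \sigma(t)=t+y(\tau(t)-t).
\]
It specializes to the identity at $y=0$ and to $\tau$ at $y=1$.

Write $u=f(t)$ with $f\in k[[T]]$. By Weierstrass preparation, $f(T)-u$ is a
unit of $k[[u]][[T]]$ times $\prod_{\gamma\in\Gamma}(T-\gamma(t))$. The $t$-adic
order of $\sigma(t)-\gamma(t)$ is at least the number of $i\in\{0,\dots,m\}$
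with $\gamma\in\Gamma_i$. Substituting $T=\sigma(t)$ therefore gives
\begin{equation}
\label{move}
\nu(\sigma(u)-u)\geq\frac1{|\Gamma|}\sum_{i=0}^m|\Gamma_i|=1+b.
\end{equation}

We seek a fixed point of the map
\[
\Theta(g)=\sigma(C)g^{(p)}C^{-1}=D\,\Psi(g),\qquad
D=A\,(\sigma(u)/u)^\mu A^{-1}.
\]
By \eqref{move}, $\nu(D-1)\geq b$. Call $g\in\GL_d(R[1/t])$ \emph{admissible} if
$g^T\sigma(B)g=\lambda B$ for some $\lambda\in R^\times$. Applying Frobenius to
this equation and using \eqref{Bfrob} shows that $\Theta(g)$ is then admissible,
with multiplier $\lambda^p(\sigma(u)/u)^w$.

The matrix $S=B^{-1}\sigma(B)$ satisfies $S^TB=BS$. It has $\nu(S-1)\geq1+b$, by
Lemma~\ref{form} and \eqref{move}. As $p$ is odd, the binomial series defines
$g_0=S^{-1/2}$. This matrix is admissible, since
$g_0^TBSg_0=Bg_0Sg_0=B$, and $\nu(g_0-1)\geq1+b$.

Put $g_{j+1}=\Theta(g_j)$ and $h_j=g_j^{-1}g_{j+1}$. Each $h_j$ is a similitude
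of $B$, and $h_{j+1}=\Psi(h_j)$. From $h_0=g_0^{-1}D\,\Psi(g_0)$ and
\eqref{crude} we get $\nu(h_0-1)\geq b$. Lemma~\ref{contract} now gives
inductively
\[
\nu(h_j-1)\geq\frac{w-1}{p-1}+p^j\Bigl(b-\frac{w-1}{p-1}\Bigr).
\]
The right side tends to infinity. So the $g_j$ converge to a matrix
$g\in\GL_d(R)$ with $\sigma(C)g^{(p)}=gC$.

The matrix $Y=\sigma(X)gX^{-1}$ satisfies $Y^{(p)}=Y$. Since $R[1/t]$ is a
domain, the entries of $Y$ lie in $\F_p$, and in particular do not involve $y$.
At both $y=0$ and $y=1$ the map $\sigma$ fixes $F$, so that every $g_j$
specializes to $1$, and hence so does $g$. Specializing at $y=0$ gives $Y=1$.
Specializing at $y=1$ then gives $\tau(X)=X$, contradicting $\tau\neq1$.
\end{proof}

For $w=2$ the theorem says that representations of K3 type obey the same bound
as abelian varieties, in agreement with the Kuga--Satake construction. We will
use it with $p=7$ and $w=4$.

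\section{Analytic lower bounds}
\label{analytic}

In this section $L$ is a number field of degree $n$ and root discriminant
$\delta$, and $\gamma$ is Euler's constant. The method is that of Odlyzko,
Serre, and Poitou, and our reference is \cite{Po}.

\subsection{Unconditional bounds}
The following inequalities are proved in \cite{Po}, with somewhat smaller
constants in place of $7.1$ and $8.6$:
\begin{align}
\label{cx}
\log\delta&\geq3.1082-7.1\,n^{-2/3}&&\text{for $L$ totally complex,}\\
\label{real}
\log\delta&\geq4.1082-8.6\,n^{-2/3}&&\text{for $L$ totally real.}
\end{align}
The main terms come from $\gamma+\log4\pi=3.10824\ldots$.

\subsection{Bounds from a zero-free half-plane}
Let $L$ be totally complex and assume $Z(\frac12+a)$. For $b>0$ take the test
function $\phi(x)=e^{-x^2/4b}/\cosh(ax)$. The real part of
$\int_{-\infty}^\infty\phi(x)e^{(s-1/2)x}\,dx$ is positive on the lines
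$\re s=\frac12\pm a$, being there the Fourier transform of a Gaussian. By the
maximum principle it is nonnegative between them. So the terms of Weil's
explicit formula coming from zeros and from primes may be dropped, leaving
\begin{equation}
\label{weil}
\log\delta\geq\gamma+\log8\pi-\int_0^\infty\frac{1-\phi(x)}{2\sinh(x/2)}\,dx
-\frac4n\int_0^\infty\phi(x)\cosh(x/2)\,dx.
\end{equation}
Here $\gamma+\log8\pi=3.80138\ldots$.

\subsection{The case $Z(7/8)$}
Take $a=3/8$. The substitution $c=\cosh(x/8)$ and partial fractions give
\begin{align*}
\int_0^\infty\frac{1-1/\cosh(3x/8)}{2\sinh(x/2)}\,dx
&=\int_1^\infty\frac{(2c+1)^2\,dc}{c^2(c+1)(2c^2-1)(4c^2-3)}\\
&=\frac13-\log4+\frac{16\log(2+\sqrt3)}{3\sqrt3}-2\sqrt2\log(1+\sqrt2),
\end{align*}
which is $0.50931\ldots$. Since $1-e^{-x^2/4b}\leq x^2/4b$ and
$1/\cosh(3x/8)\leq2e^{-3x/8}$, the rest of the first integral in \eqref{weil} is
at most
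\[
\frac1b\sum_{j\geq0}(j+7/8)^{-3}<\frac7{4b}.
\]
In the second integral we use $\cosh(x/2)\leq e^{x/8}\cosh(3x/8)$ and extend the
range to the whole line. The result is
\begin{equation}
\label{quasi}
\log\delta\geq3.2920-\frac7{4b}-\frac8n\sqrt{\pi b}\,e^{b/64}.
\end{equation}

\subsection{The case $Z(1/2)$}
Take $a=0$ and expand $1/(2\sinh(x/2))$ as $\sum_{j\geq0}e^{-(j+1/2)x}$. The
terms with $j\geq1$ contribute at most $(14\zeta(3)-16)/4b<0.21/b$ to the first
integral in \eqref{weil}. For $j=0$, the inequality
$e^{z^2}\int_z^\infty e^{-t^2}dt>1/(z+\sqrt{z^2+2})$ of \cite[7.1.13]{AS}, at
$z=\sqrt b/2$, bounds the contribution by $2-4/(1+\sqrt{1+8/b})$. The second
integral equals $\sqrt{\pi b}\,e^{b/4}$. Thus
\begin{equation}
\label{grh}
\log\delta\geq1.8013+\frac4{1+\sqrt{1+8/b}}-\frac{0.21}b
-\frac4n\sqrt{\pi b}\,e^{b/4}.
\end{equation}

\section{Fields ramified only at $7$}
\label{fields}

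From now on $p=7$. For $s\leq5/6$, let $\cL(s)$ be the set of finite Galois
extensions of $\Q$ that contain $\Q(\zeta_7)$, are unramified outside $7$, and
have slope at most $s$. For $L\in\cL(s)$ write
\[
n=[L:\Q],\qquad G=\Gal(L/\Q),\qquad H=\Gal(L/\Q(\zeta_7)).
\]
Let $P$ be a Sylow $7$-subgroup of $H$ and let $c\in G$ be a complex
conjugation. Our goal is to show that $H=P$.

\subsection{Three small quotients}
The discriminant bounds are too weak in low degree to give this directly. We
first dispose of the low-degree possibilities, unconditionally.

\begin{lemma}
\label{small}
For every $L\in\cL(5/6)$ the following hold.
\begin{itemize}
\item[(i)] The group $H$ is generated by its Sylow $7$-subgroups.
\item[(ii)] If $H$ is a $7$-group, then $c$ acts by $-1$ on its Frattini
quotient.
\item[(iii)] The group $H$ is not isomorphic to $\PSL_2(\F_7)$.
\end{itemize}
\end{lemma}

\begin{proof}
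(i) Passing to the fixed field of these subgroups, we must show that $H=1$ if
$7\nmid|H|$. Here \eqref{upper} gives $\log\delta<\log7<1.95$, while \eqref{cx}
gives $\log\delta>2.07$ for $n\geq18$. So $|H|\leq2$. Then $H$ is central with
cyclic quotient, and $G$ is abelian. The Kronecker--Weber theorem gives
$L=\Q(\zeta_7)$.

(ii) The Frattini quotient is a sum of $\F_7$-valued characters of $G/H$. If one
of them is even, then $G$ has a quotient of order $42$ in which $c$ is central.
So $L$ contains a totally real Galois field of degree $21$ which contains the
cubic subfield of $\Q(\zeta_7)$. Its ramification index is $3$ or $21$. Its
slope therefore lies in $\frac13\Z$, and so is at most $2/3$. For this field
\eqref{upper} gives $\log\delta\leq\frac{32}{21}\log7<2.966$, while \eqref{real}
gives $\log\delta>2.978$.

(iii) Otherwise conjugation on $H$ defines $G_\Q\to\Aut(H)=\PGL_2(\F_7)$, with
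image containing $\PSL_2(\F_7)$. If $c$ maps to $1$, we obtain a totally real
field of degree at least $168$. For it \eqref{real} gives $\log\delta>3.8$, while
\eqref{upper} gives $\log\delta<\frac{11}6\log7<3.6$. If $c$ does not map to
$1$, Tate's lifting theorem \cite[\S6]{Se2} provides an odd irreducible
representation $G_\Q\to\GL_2(\overline{\F}_7)$ unramified outside $7$. By the
level one case of Serre's conjecture \cite{Kh}, a twist of it comes from a cusp
form of level one and weight at most $8$. There is no such form.
\end{proof}

\subsection{Minimal counterexamples}
A counterexample of moderate degree has a small Sylow subgroup, and so benefits
from the factor $1-1/q$ in \eqref{upper}. The next lemma makes this precise.

\begin{lemma}
\label{minimal}
Let $L\in\cL(s)$ have least degree subject to $H$ not being a $7$-group. Then
either $n\geq169344$, or else $|P|=7$ and $n\geq2688$.
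\end{lemma}

\begin{proof}
Assume $n<169344$, that is, $|H|<28224=168^2$. Let $N\subseteq H$ be a minimal
normal subgroup of $G$. By minimality $H/N$ is a $7$-group, so $N$ is not. A
second such subgroup would embed in $H/N$, which is impossible for the same
reason. Hence every nontrivial normal subgroup of $G$ inside $H$ contains $N$.

Suppose first that $N=S^r$ with $S$ nonabelian simple. Then $r\leq2$, and $H$
embeds in $\Aut(N)$. The list of simple groups of order less than $28224$
\cite{Atlas} shows that $49\nmid|S|$ and $7\nmid|\Out(S)|$. So $H=N$. By
Lemma~\ref{small}(i), $7$ divides $|S|$. Thus $|S|\geq168$, $r=1$, and $|P|=7$.
Lemma~\ref{small}(iii) then gives $|S|\geq504$, and $n\geq3024$.

Suppose next that $N$ is an elementary abelian $\ell$-group, $\ell\neq7$. Then
$H=N\rtimes P$, and $P\neq1$ by Lemma~\ref{small}(i). The centralizer of $N$ in
$P$ is the largest normal $7$-subgroup of $H$, hence is trivial. So $G/N$ acts
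on $N$, with $P\cong H/N$ acting faithfully. By Lemma~\ref{small}(ii), applied
to the fixed field of $N$, the involution $c$ inverts the Frattini quotient of
$H/N$. It therefore inverts $H/N$ itself whenever this group is abelian.

If $|P|=7$, the eigenvalues of a generator on $N$ include a primitive seventh
root of unity together with its inverse. So $\dim N\geq2$, and $\dim N\geq6$ for
$\ell=2,3,5$. Thus $|N|\geq64$ and $n\geq6\cdot7\cdot64=2688$.

It remains to exclude $|P|\geq49$. In that case $|N|<576$ and $49$ divides
$|\Aut(N)|$, which forces
\[
|N|\in\{2^6,2^7,2^8,2^9,197,491\}.
\]
Only for $2^9$ is $|\Aut(N)|$ divisible by $343$, and $343\cdot2^9>28224$. So
$|P|=49$, and $c$ inverts $H/N$. This rules out $197$ and $491$, for which
$\Aut(N)$ is abelian. As $2$ has order $21$ modulo $49$, the group $P$ is not
cyclic. The characters of $P$ on $N\otimes\overline{\F}_2$ are stable under
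squaring and inversion, so the nontrivial ones come in sets of six with a common
kernel. Faithfulness requires two such sets. Thus $\dim N\geq12$, a
contradiction.
\end{proof}

\subsection{Comparison of bounds}
Table~\ref{compare} treats both alternatives of Lemma~\ref{minimal}. Its upper
bounds come from \eqref{upper}: they are $(1+6s/7)\log7$ in the middle block and
$(1+s)\log7$ in the right block, rounded up. The lower bound $3.071$ is
\eqref{cx} at $n=2688$. The bound $3.262$ is \eqref{quasi} with $b=64$. The
bounds $3.386$ and $3.595$ are \eqref{grh} with $b=10$ and $b=20$ respectively.

\begin{table}[htb]
\[
\begin{array}{cc|cc|cc}
&&\multicolumn{2}{c|}{|P|=7,\ n\geq2688}&\multicolumn{2}{c}{n\geq169344}\\
s&\text{hypothesis}&\text{upper}&\text{lower}&\text{upper}&\text{lower}\\
\hline
1/2&\text{none}&2.780&3.071&2.919&3.071\\
2/3&Z(7/8)&3.058&3.071&3.244&3.262\\
5/6&Z(1/2)&3.336&3.386&3.568&3.595
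\end{array}
\]
\caption{\label{compare}Bounds on $\log\delta$ for a minimal counterexample}
\end{table}

Each lower bound exceeds the corresponding upper bound, which proves the
following theorem.

\begin{thm}
\label{sevengroup}
The group $\Gal(L/\Q(\zeta_7))$ is a $7$-group for every $L\in\cL(1/2)$. The
same holds for $\cL(2/3)$ assuming $Z(7/8)$, and for $\cL(5/6)$ assuming
$Z(1/2)$.
\end{thm}

The case $s=1/2$ is in substance what underlies the results of \cite{Ab1,Fo2} in
degree three. Theorem~\ref{slope} makes it available in degree four.

\section{Hodge numbers}
\label{hodge}

\subsection{Extensions of cyclotomic characters}
The step from residual representations to $7$-adic ones follows \cite{Fo2}. We
include it because our range of weights is larger.

\begin{lemma}
\label{lift}
Let $V$ be a $\Q_7$-representation of $G_\Q$, unramified outside $7$ and
crystalline at $7$ with Hodge--Tate weights in $[0,5]$. Let $T$ be a stable
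lattice. If every composition factor of $T/7T$ has the form $\F_7(i)$, then
every composition factor of $V$ has the form $\Q_7(i)$.
\end{lemma}

\begin{proof}
Consider a subquotient $M$ of some $T/7^nT$ lying in an exact sequence
\[
0\to\F_7(i)\to M\to\F_7(j)\to0,\qquad0\leq i<j\leq5.
\]
The two characters differ, so $M$ is killed by $7$. At $7$ the sequence
corresponds to $0\to N_j\to N\to N_i\to0$. For a lift $e\in N$ of $e_i$ we have
$\varphi_i(e)=e+\alpha e_j$ with $\alpha\in\F_7$, while
$\varphi_i(e_j)=7^{j-i}e_j=0$. So $e+\alpha e_j$ spans a complement to $N_j$,
and $M$ splits locally. Consequently $M$ cuts out an everywhere unramified
abelian extension of $\Q(\zeta_7)$. That field has class number one, so $G_\Q$
acts on $M$ through a group of order $6$. Thus $M$ splits globally.

By exchanging adjacent factors we can now arrange a composition series of
$T/7^nT$ so that the larger twists lie at the bottom. This gives a filtration
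$T/7^nT=M^0\supseteq\dots\supseteq M^6=0$ in which $M^i/M^{i+1}$ has only the
factor $\F_7(i)$. By \S\ref{FL}, $(M^i/M^{i+1})(-i)$ is unramified at every
prime, hence has trivial action by Minkowski's theorem. Therefore
\[
(g_5-\chi^5(g_5))\cdots(g_1-\chi(g_1))(g_0-1)
\]
kills $T/7^nT$ for all $g_0,\dots,g_5\in G_\Q$ and all $n$. So it kills $V$, and
the lemma follows.
\end{proof}

\subsection{Representations of conductor one}
We can now combine the local and global results.

\begin{thm}
\label{reps}
Let $V$ be a $\Q_7$-representation of $G_\Q$, unramified outside $7$ and
crystalline at $7$ with Hodge--Tate weights in $[0,w]$. Every composition factor
of $V$ is a power of the cyclotomic character in each of the following cases:
\begin{itemize}
\item[(a)] $w=4$, each of the weights $0$ and $4$ occurs at most once, and $V$
has a nondegenerate symmetric equivariant pairing into $\Q_7(4)$;
\item[(b)] $w=4$ and $Z(7/8)$ holds;
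\item[(c)] $w=5$ and $Z(1/2)$ holds.
\end{itemize}
\end{thm}

\begin{proof}
Let $s$ be $1/2$, $2/3$, $5/6$ in the respective cases. We claim that for some
stable lattice $T$, every composition factor of the $G_\Q$-module $T/7T$ has
slope at most $s$. In cases (b) and (c) this is Lemma~\ref{fontaine}.

In case (a), choose $T$ maximal among stable lattices contained in their dual
$T^\#$. Then $7T^\#\subseteq T$. Indeed, if the least $r$ with
$7^rT^\#\subseteq T$ were at least $2$, the pairing would be integral on the
larger lattice $T+7^{r-1}T^\#$. The pairing makes $T/7T^\#$ satisfy (O2), and
$7$ times the pairing does the same for $T^\#/T$. Moreover $T/7T$ is an
extension of $T/7T^\#$ by $7T^\#/7T\cong T^\#/T$, so both modules satisfy (O1).
Theorem~\ref{slope} bounds their slopes by $3/6$, proving the claim.

Let $M$ be a composition factor of $T/7T$. The field cut out by
$M\oplus\F_7(1)$ lies in $\cL(s)$, so $G_{\Q(\zeta_7)}$ acts on $M$ through a
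$7$-group by Theorem~\ref{sevengroup}. A normal $7$-subgroup acts trivially on a
simple module in characteristic $7$. Hence $M\cong\F_7(i)$ for some $i$, and
Lemma~\ref{lift} applies.
\end{proof}

If $V$ in Theorem~\ref{reps} is pure, then only one power of $\chi$ can occur,
and $V$ has a single Hodge--Tate weight.

\subsection{Varieties}
Let $X$ be a smooth proper variety over $\Q$ with good reduction at every prime.
Let $V$ be the dual of $H^m(X_{\overline{\Q}},\Q_7)$. It is unramified outside
$7$, and it is pure by Deligne's theorem. It is crystalline at $7$, and the
weight $i$ occurs with multiplicity $h^{i,m-i}(X)$ \cite{Ts}.

For $m=4$ there is always a nondegenerate symmetric pairing
$V\times V\to\Q_7(4)$. When $X$ is a fourfold it is given by Poincar\'e duality.
In general, choose a birational morphism $X'\to X$ with $X'$ smooth and
projective over $\Q$. An ample class and the Lefschetz decomposition give a
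Galois-equivariant symmetric form on $H^4(X')$ which polarizes its Hodge
structure. This form stays nondegenerate on the Hodge substructure $H^4(X)$.

Theorem~\ref{reps} and Hodge symmetry now yield our main result.

\begin{thm}
\label{main}
Let $X$ be a smooth proper variety over $\Q$, of any dimension, with good
reduction at every prime.
\begin{itemize}
\item[(a)] If $h^{4,0}(X)\leq1$, then $h^{4,0}(X)=h^{3,1}(X)=0$.
\item[(b)] If $Z(7/8)$ holds, then $h^{4,0}(X)=h^{3,1}(X)=0$.
\item[(c)] If $Z(1/2)$ holds, then the fifth Betti number of $X$ is zero.
\end{itemize}
\end{thm}

\begin{cor}
No smooth proper fourfold over $\Q$ of geometric genus one has good reduction at
every prime. In particular there is no Calabi--Yau fourfold over $\Z$.
\end{cor}

\subsection{Hypersurfaces}
Consider a smooth hypersurface of dimension $n\geq3$ and degree $d\geq3$. Put
$r=\lfloor(n+1)/d\rfloor$ and $w=n-2r$, so that $w\geq1$. By Griffiths'
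description of the primitive cohomology, its outermost nonzero Hodge numbers are
$h^{n-r,r}=h^{r,n-r}$. They equal $1$ when $d$ divides $n+2$. The dual of
$H^n_{\rm prim}(r)$ is thus a pure representation with extreme weights $0$ and
$w$, and the cup product on it is symmetric for even $n$. The cases $w\leq3$ are
excluded over $\Z$ by \cite{Ab1,Fo2}. Theorem~\ref{reps} adds the following.

\begin{cor}
There is no smooth sextic fourfold, quartic sixfold, or cubic tenfold over $\Z$.
Under $Z(7/8)$ there is no smooth hypersurface over $\Z$ with $w=4$, and hence
none of dimension four and degree at least three. Under $Z(1/2)$ the same holds
for $w=5$ and dimension five.
\end{cor}

\subsection{Beyond degree five}
For general cohomology in degree six, the bound $p^{1+6/(p-1)}$ on root
discriminants is smallest at $p=11$, where it is about $46.4$. The limit of the
lower bounds under the generalized Riemann hypothesis is
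$8\pi e^\gamma\approx44.8$. So degree five is the last one that a direct
comparison of these two estimates can reach. Problem \textbf{1} remains open for
$6\leq m\leq10$, even under that hypothesis.

\end{document}
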